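\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\indent\sc Definition}
\newtheorem{example}[theorem]{\indent\sc Example}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ddbar}{\partial\bar{\partial}}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Uniform global generation for singular Hermitian metrics]{Uniform global generation and vanishing for positively curved singular Hermitian metrics on vector bundles}
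\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E(h)$ be the sheaf of locally square integrable holomorphic sections of a Griffiths semipositive singular Hermitian metric $h$.
We prove two results.
The first is that these sheaves are coherent and, on a projective manifold, form a bounded family: a twist depending only on the dimension, the rank and the degrees makes all of them globally generated and kills their higher cohomology.
Nothing is assumed about the singularities of $h$.
The second is that this twist must be at least doubly exponential in the dimension, even for metrics induced by global sections. In particular, no power of the determinant depending only on the dimension and the rank suffices.
\end{abstract}

\maketitle

\section{Introduction}
The aim of this paper is to prove a uniform version of the coherence theorem for the higher rank analogue of multiplier ideal sheaves.
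Let $E$ be a holomorphic vector bundle on a complex manifold $X$, and let $h$ be a measurable Hermitian metric on $E$, finite and positive definite almost everywhere.
As in \cite{BP} and \cite{Rau}, $h$ is called {\it positively curved} (or {\it Griffiths semipositive}) if $|\xi|^2_{h^*}$ is plurisubharmonic for all local holomorphic sections $\xi$ of $E^*$.
We write $E(h)$ for the sheaf of holomorphic sections $s$ with $|s|_h\in L^2_{loc}$ (\cite{deC}).

Hosono \cite[Theorem 1.1]{Hos} proved that $E(h)$ is coherent if $h$ is the quotient metric induced by finitely many sections which generically generate $E$.
Such a metric is locally comparable to a positively curved one.
Inayama \cite[Conjecture 1.1]{Ina2} conjectured coherence for all positively curved metrics, and proved it when $\det h$ has discrete unbounded locus.
It is also known when $\det h$ has analytic singularities \cite{Zou}, when $h$ is Nakano semipositive \cite{Ina1}, and when $h$ has a finite Gram scalarization \cite{Wu}.
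The general case is listed as open in \cite{Liu}; see also \cite{Wat}.

For line bundles, Nadel's theory \cite{Nad} gives much more than coherence.
If $H$ is very ample and $n=\dim X$, then $K_X\otimes E(h)\otimes H^{n+1}$ is globally generated and has no higher cohomology, whatever $h$ is.
The same holds for Nakano semipositive metrics \cite{Ina1}.
These results rest on $L^2$ estimates which fail under Griffiths positivity.
Our first main result says that a twist independent of the metric exists nevertheless.

\begin{theorem}\label{main1}
Let $h$ be a positively curved singular Hermitian metric on a vector bundle $E$ of rank $r$ over a complex manifold $X$ of dimension $n$.

$(1)$ The sheaf $E(h)$ is coherent. For each of its germs $s$, $|s|_h$ is in $L^p$ for some $p>2$.

$(2)$ Assume that $X$ is projective, and that $H$ is a very ample line bundle with $H^n\le d$ and $c_1(E)\cdot H^{n-1}\le d$.
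There is an integer $m_0$, depending only on $n$, $r$ and $d$, such that for all $m\ge m_0$ the sheaf $K_X\otimes E(h)\otimes H^m$ is globally generated and
\[H^q(X,K_X\otimes E(h)\otimes H^m)=0\qquad(q\ge1).\]
\end{theorem}

The main assertion is (2). Part (1), which contains Hosono's theorem and Inayama's conjecture, is obtained along the way.

\begin{corollary}\label{hilb}
Fix a projective manifold $X$, a very ample $H$ and a vector bundle $E$. As $h$ runs through all positively curved singular Hermitian metrics on $E$, the sheaves $E(h)$ have only finitely many Hilbert polynomials.
\end{corollary}

In view of Griffiths' vanishing theorem, one would expect a twist of the form $(\det E\otimes H)^{c}$ with $c=c(n,r)$ to be enough.
Our second main result shows that this is false, already for Hosono's metrics.

\begin{theorem}\label{main2}
For every $j\ge1$ there are integers $n,r=O(j)$ with the following property.
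For every $e\ge2$, the bundle $E=\OO_{\PP^n}(e+3)^{\oplus r}$ has a positively curved metric $h$, induced by global sections, such that $E(h)\otimes\OO(m)$ is not globally generated for any $m<e^{2^j}-e-3$.
\end{theorem}

We do not determine the true growth of $m_0$. Our proof uses resolution of singularities in families and gives no explicit upper bound.

We sketch the proof of Theorem \ref{main1} (2).
Following the approach of \cite{BFJ} and \cite{JM2} in the line bundle case, we test integrability by valuations, here on $\PP(E)$.
By eliminating one variable at a time, we show that it suffices to use valuations which are monomial in polynomials of bounded degree.
This step is a quantitative relative of the Jonsson--Musta\c{t}\u{a} conjecture \cite{JM1}, for which see \cite{Xu} and \cite{ZV}; we do not use those two papers.
The valuations obtained form cones, indexed by the points of an algebraic set, and we must show that boundedly many cones suffice.
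Positivity enters twice here. It makes the integrability condition on each cone a convex condition, which can be controlled at boundedly many points.
It also gives, through the Schwarz lemma, a gap in the rate at which the weight of $h$ can vary along a fiber of $\PP(E)$.
Example \ref{quotient} shows that boundedness fails for general differences of plurisubharmonic weights.

The paper is organized as follows.
Section \ref{prelim} contains preliminaries, and Section \ref{complexity} the elimination argument.
In Sections \ref{growth} and \ref{bounds} we treat metrics of polynomial growth on $\C^n$.
The two main theorems are proved in Sections \ref{global} and \ref{syz}.

\section{Plurisubharmonic weights and quasi-monomial valuations}\label{prelim}

A basic reference for the analytic facts below is \cite{Dem}.

\subsection*{\indent Notation.}
We abbreviate plurisubharmonic to psh.
We write $f\lesssim g$ if locally $f\le Cg$, and $L^{2+}$ for the union of the spaces $L^p$, $p>2$.
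We put $\R_+=[0,\infty)$.
A submodule of $\C[x_1,\dots,x_l]^p$ is called {\it bounded} if $l$, $p$ and the degrees of some set of generators are bounded in terms of the data under discussion.
Ideals of varieties of bounded degree are bounded. Boundedness is preserved by intersecting boundedly many modules, taking syzygies, eliminating variables, homogenizing, and passing to a suitable primary decomposition, which has boundedly many components.
A bounded graded module has bounded Castelnuovo--Mumford regularity.
For these classical facts see \cite{Sei} and \cite{DS}.

\subsection{Weights of a positively curved metric}
Let $h$ be positively curved on $U\times\C^r$, where $U\subset\C^n$.
We use the everywhere defined representative of $h^*$ for which
\[\Phi(z,\xi)=\log|\xi|_{h^*(z)},\qquad \varphi(z)=\tfrac12\log\det h^*(z)\]
are psh (\cite{BP}, \cite{Rau}).
It is locally bounded, so $e^{2\varphi}I\lesssim h^*\lesssim I$.
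We always take $\xi$ in one of the $r$ affine pieces $\{\xi_i=1\}$ of $\PP^{r-1}$.
For a holomorphic section $s$ we have
\begin{equation}\label{pointwise}
e^{\varphi}\lesssim e^{\Phi},\qquad |s\cdot\xi|\,e^{-\Phi}\le|s|_h\lesssim e^{-\varphi}.
\end{equation}
Put $W=e^{\varphi-(r+1)\Phi}$.
The measure $e^{2\varphi-2r\Phi}d\xi$ is the Fubini--Study volume of $h^*(z)$. Hence, wherever $\varphi(z)>-\infty$,
\begin{equation}\label{fiber}
\int e^{2\varphi-2r\Phi}d\xi=c_r,\qquad\int|s\cdot\xi|^2W^2d\xi=c_r'\,|s|^2_h
\end{equation}
with positive constants $c_r,c'_r$.
For a germ $s$ at $x$, the following are equivalent:
\begin{itemize}
\item[(a)] $|s|_h\in L^{2+}$ near $x$;
\item[(b)] $|s|_he^{-\varepsilon\varphi}\in L^2$ near $x$ for some $\varepsilon>0$;
\item[(c)] $|s\cdot\xi|W\in L^{2+}$ near each point over $x$.
\end{itemize}
Indeed, small powers of $e^{-\varphi}$ are integrable, so (a) and (c) imply (b) by H\"older's inequality and \eqref{fiber}.
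The converses follow from $|s|_h\lesssim e^{-\varphi}$ and $W\lesssim e^{-r\varphi}$.
These germs form a sheaf $E(h)_+\subset E(h)$.

For a psh function $u$, let $\mathfrak b_m(u)$ be the coherent ideal of germs $g$ with $|g|e^{-mu}\in L^2$. Put $u_m=\frac1m\log\max|g_i|$ for generators $g_i$ of this ideal.
Demailly's approximation theorem gives
\begin{equation}\label{demailly}
e^{u}\lesssim e^{u_m},\qquad e^{u_m-u}\in L^{2m}_{loc}.
\end{equation}
Therefore $W_m=e^{\varphi_m-(r+1)\Phi_m}$ satisfies
\begin{equation}\label{Wm}
(W/W_m)^{\pm1}\in L^{2m/(r+1)}_{loc}.
\end{equation}
If $u\le a\log(1+|x|)+O(1)$ on $\C^k$ with $a\in\N$, then $\mathfrak b_m(u)$ is generated by polynomials of degree at most $am$, by Nadel vanishing and Mumford's lemma on $\PP^k$.

\subsection{Quasi-monomial valuations}
A {\it chart} over $\C^k$ is a dominant morphism $\mu:Y\to\C^k$ from a smooth variety, together with a point $o\in Y$ and regular local coordinates $y_1,\dots,y_l$ vanishing at $o$.
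For $t\in\R_+^l$ and a germ $g=\sum g_\alpha y^\alpha$, put
$v_t(g)=\min\{\alpha\cdot t\,;\,g_\alpha\ne0\}$.
The sum of the terms of minimal weight is the initial form $\ini g$.

By a {\it valuation on $\C^k$} we mean the restriction of some $v_t$ to $\C(x_1,\dots,x_k)$.
Equivalently (\cite[Proposition 3.7]{JM1}), it is a real valuation, trivial on $\C$ and nonnegative on polynomials, which has a {\it monomial system}: $k$ polynomials whose initial forms are algebraically independent in the graded ring of the valuation.
The valuation has {\it complexity at most $N$} if these can be chosen of degree at most $N$.

The {\it logarithmic minors} of $g=(g_1,\dots,g_k)$ are the $k\times k$ minors of $(y_i\,\partial g_j/\partial y_i)$.
Their values are at least $\sum v_t(g_j)$.
By the Jacobian criterion, equality holds for some minor if and only if the $\ini g_j$ are algebraically independent.
Thus, if $v$ is the restriction of $v_t$ and $g$ is a monomial system, the chain rule gives
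\begin{equation}\label{A}
A(v):=\min_\Delta v_t(\Delta)=\sum_jv(g_j)-v(\Jac g),
\end{equation}
where $\Delta$ runs through the logarithmic minors of $\mu$.
So $A(v)\ge0$ depends only on $v$. It is the log discrepancy.

Let $\mathbb D$ be a small polydisc around $o$, and put $D_T(y)=(e^{-Tt_i}y_i)_i$.
For holomorphic $g$, the function $e^{Tv_t(g)}g\circ D_T$ converges uniformly to $\ini g$ as $T\to\infty$.
For psh $u$, the Kiselman number is
\begin{equation}\label{kis}
v_t(u)=-\lim_{T\to\infty}T^{-1}\sup_{\mathbb D}u\circ D_T.
\end{equation}
The supremum is a convex function of $Tt$. Hence $v_t(u)$ is concave, homogeneous and nondecreasing in $t$, and
\begin{equation}\label{upper}
u\circ D_T\le-Tv_t(u)+O(1)\quad\text{on }\mathbb D.
\end{equation}
The next lemma is a form of the volume estimate used in \cite{JM2}.

\begin{lemma}\label{box}
Let $u$ be psh near $o$, and let $g=\prod|g_i|^{a_i}$ with $g_i\not\equiv0$ holomorphic and $a_i\in\R$.
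Assume that $ge^{-u}\lesssim\Psi\circ\mu$ for some $\Psi\in L^2_{loc}(\C^k)$, outside the zeros of the $g_i$ and the preimage of a null set. Then
\[\gamma:=A(v)+\sum a_iv_t(g_i)-v_t(u)\ge0,\]
and $\gamma>0$ if $A(v)>0$.
\end{lemma}

\begin{proof}
Take a minor $\Delta$ attaining \eqref{A}. Take a small $k$-dimensional ball $Q\subset\mathbb D$, parallel to the coordinates occurring in $\Delta$, on whose closure $\ini\Delta$, the $\ini g_i$ and the $y_i$ have no zeros.
On $Q$, the Jacobian of $\mu\circ D_T$ is comparable to $e^{-TA(v)}$.
Since $\mu$ and the $y_i$ are algebraic, the cardinalities of the fibers of this map are bounded independently of $T$.
So its image $U_T$ has volume comparable to $e^{-2TA(v)}$, and \eqref{upper} gives $\int_{U_T}\Psi^2\ge ce^{-2T\gamma}$ with $c>0$.
These integrals are bounded, and they tend to $0$ if $A(v)>0$.
\end{proof}

Let $u$ be psh of logarithmic growth on $\C^k$, and write $v(u)=v_t(u\circ\mu)$.
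By \eqref{demailly} and Lemma \ref{box},
\begin{equation}\label{vm}
v(u_m)\le v(u)\le v(u_m)+A(v)/m,\qquad v(u_m)=\tfrac1m\min_iv(g_i).
\end{equation}
In particular $v(u)$ is independent of the chart and of $\mathbb D$.
By Hartogs' lemma and the maximum principle, $T^{-1}u\circ\mu\circ D_T$ then converges to $-v(u)$ in $L^1_{loc}$.
Thus for such $u$ we may replace $\mathbb D$ in \eqref{kis} by any nonempty open subset.

\section{Valuations of bounded complexity}\label{complexity}

A function on the set of valuations on $\C^k$ is called {\it tropical} if it has the form
\[\chi(v)=\min_i\Bigl(\frac{v(P_i)}{m}+\lambda_i\Bigr)\]
for a positive integer $m$, finitely many nonzero polynomials $P_i$, and $\lambda_i\in\R$.
It has {\it degree at most $C$} if we can take $\deg P_i\le Cm$.
Allowing different denominators for different $i$ gives the same class.

\begin{proposition}\label{slice}
For all $k$ and $C\ge1$ there is $N=N(k,C)$ with the following property.
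Let $\psi,\chi$ be tropical, with $\chi$ of degree at most $C$, and put $f=A+\psi-\chi$.
For every valuation $v$ on $\C^k$ there is a valuation $w$ of complexity at most $N$ with $f(w)\le f(v)$.
\end{proposition}

Write $x=(x',x_k)$ and $K=\C(x')$.
Let $w'$ be a valuation on $\C^{k-1}$, extended to an algebraic closure $\overline K$.
For $a\in\overline K$ with $w'(a)\ge0$ and for $\rho\ge0$, put
\[[w';a,\rho]\Bigl(\sum_jc_j(x_k-a)^j\Bigr)=\min_j\,(w'(c_j)+j\rho).\]
We think of this as the disc $\{c\in\overline K\,;\,w'(c-a)\ge\rho\}$, any point of which can serve as the center.
Adding the coordinate $x_k-a$ to a chart for $w'$ on $K(a)$, we see that it is a valuation on $\C^k$ with log discrepancy $A(w')+\rho$.
Every valuation on $\C^k$ has this form.
Indeed, extend it to $\overline K(x_k)$ and factor the members of a monomial system. Some factor $x_k-a$ has an initial form which is transcendental over the graded ring of $\overline K$.

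\begin{lemma}\label{atom}
Let $w'$ have complexity at most $N'$.
Let $P$ be a polynomial of total degree $d\le Cm$ which is monic of degree $d$ in $x_k$.
If at least $m$ roots of $P$, counted with multiplicity, lie in the disc $w=[w';a,\rho]$, then the complexity of $w$ is bounded in terms of $k$, $C$ and $N'$.
\end{lemma}

\begin{proof}
For $k=1$ the polynomial $x_1-a$ is a monomial system, so let $k\ge2$.
Let $g=(g_1,\dots,g_{k-1})$ be a monomial system for $w'$ of degree at most $N'$, and write $\bar g_i=\ini g_i$.
If a nonzero polynomial $Q$ has a root in the disc, then $\ini Q$ involves $\ini(x_k-a)$, so $(g,Q)$ is a monomial system for $w$.
Assume therefore that no nonzero polynomial of degree at most $N$ has a root in the disc. We will bound $N$.

Let $a_1,\dots,a_d$ be the roots of $P$.
For $Q\neq0$ of degree at most $N$ and $a_j$ in the disc, we have $\ini Q(x',a_j)=\ini Q(x',a)\ne0$.
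Choose a basis $Q_1,\dots,Q_D$ of the polynomials of degree at most $N$, adapted to the filtration by $w$. Then the elements $q_i=\ini Q_i(x',a)$ are linearly independent over $\C$.
With new variables $u_i$, put
\[\Pi(x',u)=\prod_{j=1}^d\sum_{i=1}^Du_iQ_i(x',a_j).\]
This is a nonzero polynomial of degree at most $dN$ in $x'$, because $a_j=O(1+|x'|)$.
Its norm from $K$ to $\C(g)$ is a $\C(g)$-multiple of a polynomial $\Pi_1(g,u)$ whose coefficients in $\C[g]$ have no common factor.
For general $u$, the divisor of $\Pi_1(\cdot,u)$ is part of the image under $g$ of the divisor of $\Pi(\cdot,u)$.
Cutting by a general line and using B\'ezout's theorem, we get $\deg_g\Pi_1\le dN(N')^{k}$.

Give $u_i$ the weight $-w(Q_i)$.
Then $\ini\Pi_1\in\C[\bar g,u]$ is a sum of terms of $\Pi_1$. Over the algebraic closure of $\C(\bar g)$ it is divisible by $(\sum u_iq_i)^m$.
Let $F\in\C[\bar g,u]$ be the irreducible factor divisible by $\sum u_iq_i$.
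This linear form divides $F$ exactly once and divides no other irreducible polynomial. Hence $F^m$ divides $\ini\Pi_1$, and
$\deg_{\bar g}F\le CN(N')^k$.

Up to a scalar, $F$ is a product of conjugates of $\sum u_iq_i$. So $F$ is homogeneous in $u$, and $F(\cdot,u)\ne0$ for each $u\in\C^D\setminus0$.
The coefficients of the monomials in $\bar g$ are thus forms on $\C^D$ with no common zero except $0$. There must be at least $D$ of them, so
\[\binom{N+k}{k}=D\le\bigl(CN(N')^k+1\bigr)^{k-1}.\]
This bounds $N$.
\end{proof}

\begin{proof}[\indent\sc Proof of Proposition \ref{slice}]
We use induction on $k$, the case $k=0$ being trivial.
Write $\psi$ and $\chi$ with the same $m$.
After a linear change of coordinates, each $P_i$ occurring in $\chi$ may be taken monic in $x_k$, of degree equal to its total degree.
Call a disc {\it heavy} if it contains at least $m$ roots of some $P_i$ or of $x_k^m$.
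Discs with $\rho=0$ are heavy.

Any disc can be enlarged to a heavy one without increasing $f$.
To see this, decrease $\rho$ until the disc first becomes heavy.
On this interval, as functions of $\rho$, $A$ has slope $1$, $\psi$ is nondecreasing, and $\chi$ has slope less than $1$.

So we may assume that $v=[v';a,\rho]$ contains $m$ roots of one of these polynomials $P$.
Let $a_1,\dots,a_d$ be all roots of $P$, where $d\le Cm$.
Keeping $\rho$ fixed, define
\begin{align*}
\chi'(w')&=\frac1m\sum_{j=1}^d\chi[w';a_j,\rho],\\
\psi'(w')&=\rho+\frac1m\min_{|I|=m}\Bigl(\sum_{j\in I}\psi[w';a_j,\rho]+\sum_{j\notin I}\chi[w';a_j,\rho]\Bigr).
\end{align*}
Then $f'=A+\psi'-\chi'$, evaluated at $w'$, is the mean of the $m$ smallest numbers among the $f[w';a_j,\rho]$.
In particular $f'(v')\le f(v)$.

We claim that $\psi'$ and $\chi'$ are tropical, with $\chi'$ of degree at most $C^2$.
By Taylor's formula, $\chi'(w')$ is the minimum of the numbers
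\[\frac1{m^2}\,w'\Bigl(\prod_j\partial_{x_k}^{\,l_j}P_{i_j}(x',a_j)\Bigr)+\frac1m\sum_j\Bigl(\frac{l_j\rho}m+\lambda_{i_j}\Bigr)\]
over all choices of $(i_j,l_j)$.
Let $b$ be one of the nonzero products.
All its conjugates over $K$ occur, with the same additive constant. They are integral over $\C[x']$ and of growth $O((1+|x'|)^{dCm})$.
So their $l$-th elementary symmetric function $\sigma_l$ is a polynomial of degree at most $lC^2m^2$.
The minimum of $w'$ over the conjugates is $\min_lw'(\sigma_l)/l$, by the Newton polygon.
This proves the claim for $\chi'$. The argument for $\psi'$ is the same, without the degree estimate.

By induction, $f'(w')\le f(v)$ for some $w'$ of complexity at most $N(k-1,C^2)$.
Then $f[w';a_j,\rho]\le f(v)$ for some $j$.
Enlarge this disc to a heavy one and apply Lemma \ref{atom}.
\end{proof}

\section{Singular Hermitian metrics of polynomial growth}\label{growth}

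In this section and the next, $h$ is a positively curved metric on $\C^n\times\C^r$ of {\it growth $a$}, where $a\in\N$. This means that
\[|\xi|_{h^*(z)}\le{\rm const}\cdot(1+|z|)^a|\xi|.\]
We put $M(h)=\{s\in\C[z]^r\,;\,|s|_h\in L^2_{loc}(\C^n)\}$.
Valuations are taken on the $r$ affine pieces $\C^k$ of $\C^n\times\PP^{r-1}$, where $k=n+r-1$.
We write $v(s)=v(s\cdot\xi)$, and we let $J(v)$ be the log discrepancy of the restriction of $v$ to $\C(z)$.
By \eqref{A}, $J(v)$ is the least value of a logarithmic minor of $z\circ\mu$.

\begin{lemma}\label{ineq}
For every valuation $v$ the following hold.

$(1)$ $v(\Phi)\le C_1J(v)$, where $C_1=ra+1$.

$(2)$ If $s\in M(h)$ and $J(v)>0$, then $v(\Phi)<v(s)+J(v)$.

$(3)$ $J(v)\le A(v)+v(\varphi)-r\,v(\Phi)$.
\end{lemma}

\begin{proof}
The Lelong numbers of $\varphi$ are at most $ra$, so $e^{-\varphi/C_1}\in L^2_{loc}$ by Skoda's theorem.
Now (1) and (2) follow from \eqref{pointwise} and Lemma \ref{box}, applied to the chart $z\circ\mu$.

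For (3), take a monomial system $g$ for $v|_{\C(z)}$ and $\delta>0$.
By a change of variables, $\Omega=|\Jac g|\prod|g_i|^{\delta-1}$ is in $L^2_{loc}(\C^n)$.
By \eqref{fiber}, $\Omega e^{\varphi-r\Phi}\in L^2_{loc}(\C^k)$.
Take $f\in\mathfrak b_m(\varphi)$ with $v(f)\le mv(\varphi)$.
H\"older's inequality shows that $(\Omega|f|^{1/m}e^{-r\Phi})^{m/(m+1)}\in L^2_{loc}$.
Lemma \ref{box} and \eqref{A} give
\[(1+1/m)A(v)-J(v)+\delta\sum v(g_i)+v(\varphi)-r\,v(\Phi)\ge0.\]
Let $m\to\infty$ and $\delta\to0$.
\end{proof}

\begin{proposition}\label{criterion}
There is $N=N(n,r,a)$ with the following property.
Let $s\in\C[z]^r$ and $c<1$. If $v(\Phi)\le v(s)+cJ(v)$ for all $v$ of complexity at most $N$, then $s$ is a section of $E(h)_+$.
\end{proposition}

\begin{proof}
Let $s\ne0$, let $m$ be large, and put $\theta=1-(r+3)/m\ge1/2$. We claim that
\begin{equation}\label{claim}
\theta A(v)+v(s)+v(\varphi_m)-(r+1)v(\Phi_m)\ge0
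\end{equation}
for all $v$.
The tropical function $\theta^{-1}(r+1)v(\Phi_m)$ has degree at most $2(r+1)(a+1)$. Let $N$ be the corresponding number in Proposition \ref{slice}.
If \eqref{claim} fails, it fails for some $v$ of complexity at most $N$.
For this $v$, Lemma \ref{ineq} (1) gives $A(v)\le2(r+1)C_1J(v)$.
By Lemma \ref{ineq} (3) and \eqref{vm},
\begin{align*}
J(v)+v(s)-v(\Phi)&\le A(v)+v(s)+v(\varphi)-(r+1)v(\Phi)\\
&<\frac{r+4}mA(v)\le(1-c)J(v),
\end{align*}
provided that $m$ is large in terms of $c,r,a$. This contradicts the assumption.

Apply \eqref{claim} to the divisors on a log resolution of $s\cdot\xi$, $\mathfrak b_m(\varphi)$ and $\mathfrak b_m(\Phi)$.
We get $|s\cdot\xi|W_m\in L^p_{loc}$ for $2/p=\theta+1/m$.
By \eqref{Wm}, $|s\cdot\xi|W\in L^{p'}_{loc}$ for $2/p'=1-1/m$.
\end{proof}

The next lemma uses the triangle inequality for $h^*$.

\begin{lemma}\label{gap}
Take a chart, $t\in\R^l_+$ and $\mathbf e\in\{0,1\}^l$.
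For $\beta\ge0$, put $J(\beta)=J(v_{t+\beta\mathbf e})$ and $G(\beta)=v_{t+\beta\mathbf e}(\Phi)$.
Assume that $J(\beta)\le J(0)+\kappa$ for all $\beta$.
If the right derivative of $G$ at some $\beta_0\ge\kappa$ is less than $1$, then $G$ is constant on $[\beta_0,\infty)$.
\end{lemma}

\begin{proof}
Pulling the chart back by $(y,\zeta)\mapsto(\zeta^{\mathbf e_i}y_i)_i$, we may assume that the coordinates are $(y,\zeta)$ and the weights are $(t,\beta)$.
Take $\beta_0<\beta_1<\beta<\beta_2$, and let $D_T$ be the dilation with weights $(t,\beta_1)$.

In a logarithmic minor of $z\circ\mu$, every monomial involving $\zeta$ has weight at least $J(0)+\beta_1>J(\beta_1)$.
The minors using the row $\zeta\partial_\zeta$ are divisible by $\zeta$.
Hence a minor $\Delta$ of least value uses only rows $y_i\partial_{y_i}$, $i\in I$, and $\ini\Delta$ is independent of $\zeta$.
By Cramer's rule, $z\circ\mu$ is killed by a vector field
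\[\partial_\zeta+\sum_{i\in I}\frac{\pm\Delta_i}{\zeta\Delta}\,y_i\partial_{y_i},\]
where the $\Delta_i$ are minors of value greater than that of $\Delta$.
The corresponding field for $z\circ\mu\circ D_T$ is obtained by replacing each minor by its composition with $D_T$.

Choose small balls $Q'\Subset Q$ in the $y$-space with $\ini\Delta\ne0$ on $\overline Q$, and a small $\delta>0$.
On $Q\times\{|\zeta|<\delta\}$ the field converges uniformly to $\partial_\zeta$ as $T\to\infty$.
So for large $T$, every point of $Q'\times\{|\zeta|<\delta\}$ lies on a holomorphic graph $y=y(\zeta)\in Q$, $|\zeta|<\delta$, along which $z\circ\mu\circ D_T$ is constant.

On this graph, $\xi\circ\mu\circ D_T$ is a holomorphic map into a single fiber of $E^*$, with a fixed seminorm.
By \eqref{upper}, its seminorm is $O(e^{-TG(\beta_1)})$ everywhere and $O(e^{-TG(\beta_2)})$ at $\zeta=0$.
The Schwarz lemma gives
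\[\exp(\Phi\circ\mu\circ D_T)\le C\bigl(e^{-TG(\beta_2)}+e^{-T(G(\beta_1)+\beta-\beta_1)}\bigr)\]
for $y\in Q'$ and $|\zeta|<\delta e^{-T(\beta-\beta_1)}$.
By the last remark of Section \ref{prelim},
\[G(\beta)\ge\min\{G(\beta_2),\,G(\beta_1)+\beta-\beta_1\}.\]
Concavity gives $G(\beta)<G(\beta_1)+\beta-\beta_1$. Hence $G(\beta)=G(\beta_2)$, as required.
\end{proof}

\section{Degree bounds for modules of square integrable sections}\label{bounds}

\begin{theorem}\label{affine}
If $h$ has growth $a$, then $M(h)$ is generated by elements whose degrees are bounded in terms of $n$, $r$ and $a$. Every element of $M(h)$ is a section of $E(h)_+$.
\end{theorem}

We first arrange the valuations of Proposition \ref{criterion} in an algebraic family.

\begin{definition}
A {\it family of charts} consists of affine algebraic sets $B_0$ and $\mathcal Y$, an \'etale morphism $(p,y):\mathcal Y\to B_0\times\C^k$, a section $\sigma$ of $p$ with $y\circ\sigma=0$, and a morphism $\mu:\mathcal Y\to\C^k$.
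We require $\mu$ to be dominant on the component $Y_b$ of $p^{-1}(b)$ through $\sigma(b)$, for each $b\in B_0$.
\end{definition}

A regular function $g$ on $\mathcal Y$ has an expansion $\sum g_\alpha y^\alpha$ along $\sigma$, with $g_\alpha\in\C[B_0]$.
For an irreducible closed subset $B\subset B_0$, possibly a point, and $t\in\R^k_+$, put
\[v_{B,t}(g)=\min\{\alpha\cdot t\,;\,g_\alpha|_B\not\equiv0\}.\]
This induces a valuation on $\C^k$. A chart for it is $p^{-1}(B)$ near $\sigma(b)$, for any smooth point $b\in B$, with weight $0$ on local coordinates of $B$.

\begin{lemma}\label{family}
For each $N$ there is a family of charts such that every valuation on $\C^k$ of complexity at most $N$ is $v_{b,t}$ for some point $b\in B_0$ and some $t$.
\end{lemma}

\begin{proof}
Consider the space of $k$-tuples $g$ of polynomials of degree at most $N$ with $\Jac g\not\equiv0$.
By Hironaka's theorem, generic smoothness and Noetherian induction, it is a finite union of smooth affine varieties $S$ over which the divisors $\{g_1\cdots g_k=0\}$ have a simultaneous log resolution $Z\to S\times\C^k$.
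Cover $Z$ by finitely many affine open sets $U$, with \'etale coordinates $\eta_1,\dots,\eta_k$ relative to $S$ in which each $g_i$ is a unit times a monomial.
Take $B_0=U$, $\mathcal Y=U\times_SU$, $y(b,u)=\eta(u)-\eta(b)$ and the diagonal section. Then form the disjoint union over all $S$ and $U$.

Let $v$ have monomial system $g$. Its center on the fiber $Z_g$ meets some $U$, say at $b$.
On $U\cap Z_g$ the form $\bigwedge d\log g_i$ is a regular multiple of $\bigwedge d\log\eta_i$.
By the Jacobian criterion preceding \eqref{A}, the $\ini\eta_i$ are algebraically independent.
Hence the center is a component of the common zero set of those $\eta_i$ with $v(\eta_i)>0$, and $v$ is monomial in them.
That is, $v=v_{b,t}$ with $t_i=v(\eta_i)$.
\end{proof}

From now on we fix such a family for the number $N$ of Proposition \ref{criterion}, taking one copy for each of the $r$ affine pieces. We also fix affine embeddings of $\mathcal Y$ and $B_0$.
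These depend only on $n,r,a$.

There is a constant $C_0$ such that, for $g$ of degree at most $d$ with $d\ge1$,
\begin{equation}\label{deg}
\deg g_\alpha\le C_0(d+|\alpha|),\qquad\text{and only $|\alpha|\le C_0d$ is needed in $v_{B,t}(g)$.}
\end{equation}
The first assertion holds because the $\partial/\partial y_i$ are regular vector fields.
For the second, take $b\in B$ very general, so that $v_{B,t}(g)=v_{b,t}(g)$, and assume $g|_{Y_b}\not\equiv0$.
By B\'ezout's theorem, the image under $y$ of the divisor of $g|_{Y_b}$ is defined by a polynomial of degree at most $C_0d$. The germ of $g$ at $\sigma(b)$ divides this polynomial.
For generic $t$, the monomial $\ini g$ therefore divides one of its monomials. The assertion follows for all $t$ by continuity.

By \eqref{deg} and \eqref{vm}, there is an integer $C_2=C_2(n,r,a)$ such that $v_{B,t}(\Phi)$ is $C_2$-Lipschitz in each $t_i$.
Also $J(v_{B,t})$ is the minimum of finitely many linear forms in $t$ with coefficients in $\N$.
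When $B$ is a point, \eqref{deg} applied to the logarithmic minors shows that these forms can be taken from a fixed finite set $\mathcal L$.

For $1/2\le c<1$, define
\[\Gamma_B^c=\{\alpha\in\N^k\,;\,v_{B,t}(\Phi)\le\alpha\cdot t+cJ(v_{B,t})\text{ for all }t\in\R^k_+\}.\]
This is the set of exponents of a monomial ideal.
Its minimal elements lie in $[0,C_2]^k$. Indeed, if $\alpha_i\ge C_2$, then it suffices to check the inequality for $t_i=0$.
The sets $\Gamma^c_B$ increase with $c$, so their union $\Gamma_B$ equals $\Gamma_B^{c_B}$ for some $c_B<1$.
Write $\mu^*(s\cdot\xi)=\sum s_\alpha y^\alpha$, and put
\[M_B=\{s\in\C[z]^r\,;\,s_\alpha|_B\equiv0\text{ for all }\alpha\notin\Gamma_B\}.\]
In the rest of this section, bounded means bounded in terms of $n,r,a$ and $\deg B$.

\begin{lemma}\label{MB}
The module $M_B$ is bounded and contains $M(h)$.
\end{lemma}

\begin{proof}
The ideal $\mathfrak q\subset\C[\mathcal Y]$ generated by the ideal of $B$ and the $y^\alpha$, $\alpha\in\Gamma_B$, is bounded.
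We have $s\in M_B$ if and only if $\mu^*(s\cdot\xi)$ lies in $\mathfrak q$ after completion along $\sigma(B_0)$.
By Krull's theorem, this means that it lies in the primary components of $\mathfrak q$ whose zero sets meet $\sigma(B_0)$.
So $M_B$ is bounded, by elimination.

Let $s\in M(h)$ and $s_\alpha|_B\not\equiv0$.
Let $\ell$ be one of the linear forms whose minimum is $J(v_{B,t})$, and put $\Lambda(t)=\alpha\cdot t+\ell(t)$.
It suffices to find $c<1$ with $v_{B,t}(\Phi)\le c\Lambda(t)$ for all $t$.
By Lemma \ref{ineq} (1) and (2), $v_{B,t}(\Phi)\le\Lambda(t)$, and the inequality is strict when $\Lambda(t)>0$.

Let $I$ be the set of indices $i$ such that $t_i$ does not occur in $\Lambda$, and let $\mathbf e$ be its indicator vector.
Both $J(v_{B,t+\beta\mathbf e})$ and $v_{B,t+\beta\mathbf e}(\Phi)$ are bounded in $\beta$.
By Lemma \ref{gap}, the supremum $g(t)=\sup_\beta v_{B,t+\beta\mathbf e}(\Phi)$ is attained.
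So $g<1$ on the compact set $\{t\,;\,\Lambda(t)=1,\ t_i=0\text{ for }i\in I\}$.
Since $g$ is Lipschitz, homogeneous and independent of the $t_i$ with $i\in I$, we get $g\le c\Lambda$ for some $c<1$.
\end{proof}

To compare $\Gamma_B^c$ with $\Gamma_b^c$ for $b\in B$, we use the following fact from convex geometry.

\begin{lemma}\label{convex}
Let $u_0,u_1,\dots,u_p$ be continuous convex functions on $\R^k_+$, homogeneous of degree one.
Assume that $u_0\ge0$ and that, for $j\ge1$, $u_j\le u_0$ and $u_j$ takes a negative value.
Then there is a set $\mathcal N\subset\R^k_+$, of cardinality bounded in terms of $k$ alone, such that for each $j\ge1$ some $q\in\mathcal N$ satisfies $u_j(q)<u_0(q)/2$.
\end{lemma}

\begin{proof}
Put $\tilde u_j=u_j+\varepsilon\sum t_i$, with $\varepsilon>0$ so small that each $\tilde u_j$, $j\ge1$, still takes a negative value.
The set $K=\{\tilde u_0\le1\}\subset\R_+^k$ is a compact convex body.
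By John's theorem, there are a Euclidean norm and a point $x$ with $\mathbb B(x,1)\subset K\subset\mathbb B(x,k)$, where $\mathbb B$ denotes closed balls.
Since $0\in K$, we have $K\subset\mathbb B(0,2k)$.
Take a $1$-net in $\mathbb B(0,9k)$ of bounded cardinality, and let $\mathcal N$ be its part in $\R^k_+$.

Given $j$, choose a unit vector $t\in\R_+^k$ with $\tilde u_j(t)<0$.
The ball $\mathbb B(x,1)+7kt$ lies in $\R^k_+$ and contains some $q\in\mathcal N$.
By subadditivity, $\tilde u_j(q)\le1$. Since $q$ has norm at least $5k$, we have $\tilde u_0(q)>2$.
These inequalities imply $u_j(q)<u_0(q)/2$.
\end{proof}

We also use the theorem of Waldschmidt and Skoda (see \cite[Section 10.1]{Laz}): if a nonzero polynomial of degree $D$ vanishes to order at least $m$ on a finite subset of $\C^l$, then this subset lies on a hypersurface of degree at most $lD/m$.

\begin{proposition}\label{key}
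Let $\dim B>0$ and $1/2\le c<1$.
There is a polynomial of bounded degree, not identically zero on $B$, such that $\Gamma_B^c\subset\Gamma_b^c$ for every $b\in B$ at which it does not vanish.
\end{proposition}

\begin{proof}
Take a general linear projection $\lambda:B\to\C^{\dim B}$.
It is finite, and it is \'etale over the complement of a hypersurface of bounded degree. We consider only points over this complement.

If $\Gamma^c_B\not\subset\Gamma^c_b$, then there are a minimal element $\alpha\in\Gamma_B^c$ and a form $\ell\in\mathcal L$, with $\ell(t)\ge J(v_{b,t})$ for all $t$, such that
\[u_b(t)=\alpha\cdot t+c\ell(t)-v_{b,t}(\Phi)\]
takes a negative value.
There are boundedly many pairs $(\alpha,\ell)$, so we fix one.
It suffices to show that, for every finite nonempty set $\Sigma$ of such points $b$, the set $\lambda(\Sigma)$ lies on a hypersurface of bounded degree.
Indeed, polynomials of bounded degree form a finite dimensional space, so one hypersurface then works for all these points.

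For $b\in\Sigma$, use the chart $p^{-1}(B)$ at $\sigma(b)$, now with weight $\beta$ on the coordinates of $B$. This gives the valuations
\[v_{b,t,\beta}(g)=\min_\gamma\bigl(\gamma\cdot t+\beta\ord_b(g_\gamma|_B)\bigr),\]
which increase from $v_{B,t}$ to $v_{b,t}$ as $\beta$ goes from $0$ to $\infty$.
Comparing logarithmic minors, we get
\begin{equation}\label{Jb}
J(v_{B,t})\le J(v_{b,t,\beta})\le J(v_{b,t}).
\end{equation}
Put $u_0(t)=\alpha\cdot t+c\ell(t)-v_{B,t}(\Phi)$. Then $u_b\le u_0$ by \eqref{vm}. Since $\alpha\in\Gamma^c_B$,
\[u_0(t)\ge c\bigl(J(v_{b,t})-J(v_{B,t})\bigr)\ge0.\]
By Lemma \ref{convex}, after dividing $\Sigma$ into boundedly many parts, we may assume that one point $q$ satisfies $u_b(q)<u_0(q)/2$ for all $b\in\Sigma$.

Fix $b\in\Sigma$, and put $G(\beta)=v_{b,q,\beta}(\Phi)$ and $\kappa=J(v_{b,q})-J(v_{B,q})$.
By \eqref{vm} we have $\sup G\ge v_{b,q}(\Phi)$. Hence
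\[\sup G-G(0)\ge u_0(q)-u_b(q)>u_0(q)/2\ge\kappa/4.\]
If the right derivative of $G$ at $0$ were at most $1/4$, then concavity, \eqref{Jb} and Lemma \ref{gap} would give $\sup G=G(\kappa)\le G(0)+\kappa/4$.
So there is $\beta_b>0$ with $G(\beta_b)>G(0)+\beta_b/4$.

Since $\Sigma$ is finite, \eqref{vm} provides one $m$ such that
\[v_{b,q,\beta_b}(\Phi_m)>v_{B,q}(\Phi_m)+\beta_b/4\qquad(b\in\Sigma).\]
Choose a generator $g$ of $\mathfrak b_m(\Phi)$ of degree at most $(a+1)m$, and an exponent $\gamma$ in the range given by \eqref{deg}, such that $g_\gamma|_B\not\equiv0$ and $\gamma\cdot q=m\,v_{B,q}(\Phi_m)$.
The last inequality shows that $\ord_b(g_\gamma|_B)>m/4$ for all $b\in\Sigma$.
By \eqref{deg}, the norm of $g_\gamma|_B$ under $\lambda$ is a nonzero polynomial whose degree is at most a bounded multiple of $m$.
It vanishes to order greater than $m/4$ on $\lambda(\Sigma)$.
The theorem of Waldschmidt and Skoda completes the proof.
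\end{proof}

\begin{proof}[\indent\sc Proof of Theorem \ref{affine}]
We build a list of subvarieties, starting with the components of $B_0$.
For each $B$ of positive dimension in the list, apply Proposition \ref{key} with $c=c_B$, and add the components of the zero set of the resulting polynomial on $B$.
The dimension drops at each step.
We obtain subvarieties $B_1,\dots,B_\nu$, whose number and degrees are bounded in terms of $n,r,a$.
Put $c=\max c_{B_i}<1$. By construction, each $b\in B_0$ lies in some $B_i$ with $\Gamma_{B_i}\subset\Gamma_b^c$.

By Lemma \ref{MB}, the module $M=\bigcap M_{B_i}$ is bounded and contains $M(h)$.
Let $s\in M$. If $s_\alpha(b)\ne0$, then $\alpha\in\Gamma_b^c$.
Thus $v_{b,t}(\Phi)\le v_{b,t}(s)+cJ(v_{b,t})$ for all $b$ and $t$.
By Lemma \ref{family} and Proposition \ref{criterion}, $s$ is a section of $E(h)_+$. In particular $M=M(h)$.
\end{proof}

\section{Coherence and uniform global generation}\label{global}

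\begin{proof}[\indent\sc Proof of Theorem \ref{main1} (1)]
The statement is local.
We first show that $E(h)_+$ is coherent.
For large $m$, put $1/p_m=1/2-(r+1)/m$. Let $\mathcal M_m$ be the sheaf of sections $s$ such that $|s\cdot\xi|W_m$ is locally in $L^{p_m}$ on all affine pieces.
On a log resolution of $\mathfrak b_m(\varphi)$ and $\mathfrak b_m(\Phi)$, this says that $s\cdot\xi$ vanishes along a fixed divisor.
So $\mathcal M_m$ is coherent by Grauert's theorem.
By \eqref{Wm} and H\"older's inequality, $\mathcal M_m\subset E(h)_+$, and every germ of $E(h)_+$ lies in $\mathcal M_m$ for large $m$.
Hence $E(h)_+=\sum_m\mathcal M_m$ is coherent by the strong Noetherian property.

We now prove $E(h)=E(h)_+$ by induction on $n$, starting from the trivial case $n=0$.
Let $s\ne0$ be a section of $E(h)$, and let $Z$ be the analytic set where its germ is not in $E(h)_+$.

Consider the slices $\{z_i=\tau\}$.
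For almost every $\tau$, the restriction of $h$ is a positively curved metric, the restriction of $s$ is locally square integrable, and \eqref{Wm} holds on the slice for all $m$.
By Sard's theorem, we may also assume that the slice is transverse to all strata of a log resolution of $s\cdot\xi$, $\mathfrak b_m(\varphi)$ and $\mathfrak b_m(\Phi)$, for all $m$.
Let $x$ be a point of such a slice.
By induction and H\"older's inequality, for large $m$ the function $|s\cdot\xi|W_m$ is in $L^{p_m}$ on the slice, near the fiber over $x$.
By transversality, this is decided by the same inequalities on the resolution as integrability on the whole space. So $x\notin Z$.
It follows that $Z$ is discrete.

Suppose that $0\in Z$.
By the Nullstellensatz, $|z|^l|s|_h\in L^{2+}$ near $0$ for some $l$.
Then $|z|^l|s|_he^{-\varepsilon\varphi}\in L^{2+}$ for some $\varepsilon>0$.
Take an integer $N\ge l/\varepsilon$, and a cutoff function $\chi\ge0$ with small support and equal to $1$ near $0$.
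Define a metric $\tilde h$ on $\C^n\times\C^r$ by
\[\tilde h^*=\chi^2h^*+C|z|^{2N}(1+|z|^2)I.\]
For psh $u$ we have $i\ddbar(\chi^2e^u)\ge2e^u(\chi\,i\ddbar\chi-i\partial\chi\wedge\bar\partial\chi)$.
Apply this to $e^u=|\xi|^2_{h^*}\lesssim|\xi|^2$, for a holomorphic section $\xi$.
The negative part is supported away from $0$, and for large $C$ it is absorbed by the strict positivity of $i\ddbar\log(1+|z|^2)$.
Thus $\tilde h$ is positively curved, of growth $N+1$.

Let $s'$ be the Taylor polynomial of $s$ of order $N$.
Near $0$ we have $\tilde h\le h$, and $|s-s'|_{\tilde h}$ is bounded. Away from $0$, $\tilde h$ is locally bounded.
Hence $s'\in M(\tilde h)$, and Theorem \ref{affine} gives $|s|_{\tilde h}\in L^{2+}$ near $0$.
Where $e^\varphi\ge|z|^N$, we have $\tilde h^*\lesssim h^*$, so $|s|_h\lesssim|s|_{\tilde h}$.
Elsewhere, $|s|_h\le|z|^l|s|_he^{-\varepsilon\varphi}$.
So $|s|_h\in L^{2+}$ near $0$, a contradiction.
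\end{proof}

\begin{proof}[\indent\sc Proof of Theorem \ref{main1} (2)]
Take a finite linear projection $\pi:X\to\PP^n$ with $\pi^*\OO(1)=H$, and put $F=\pi_*(K_{X/\PP^n}\otimes E)$.
This is a vector bundle with $F^*=\pi_*E^*$.
Summing $h^*$ over the sheets defines the dual of a positively curved metric $h_F$ on $F$. By a change of variables,
\[K_{\PP^n}\otimes F(h_F)=\pi_*(K_X\otimes E(h)).\]
The rank $\rho$ of $F$ is at most $rd$.
By Riemann--Roch on the preimage of a general line, its degree $e$ is at most $d+rd(d-1)/2$.
Also $e\ge0$, because $\det h_F$ is positively curved.

The bundle $F\otimes\det F$ is generically globally generated (cf.\ \cite{PT}).
Indeed, it is the direct image of the adjoint bundle
\[K_{\PP(F)}\otimes\OO_{\PP(F)}(\rho+1)\otimes\OO_{\PP^n}(n+1),\]
and $h_F$ induces a semipositive singular metric on $\OO_{\PP(F)}(1)$.
The Ohsawa--Takegoshi theorem extends all sections from a fiber on which $h_F$ is finite, this fiber being cut out by $n$ sections of $\OO_{\PP^n}(1)$.

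Choose $\rho$ generically independent sections of $F(e)$.
Their $(\rho-1)$-fold wedge products are sections of $F^*(a)$, where $a=\rho e$. They define a generic isomorphism $F\to F'=\OO(a)^{\oplus\rho}$.
The induced metric $h'$ on $F'$ is positively curved.
It satisfies $F'(h')=F(h_F)$, because $h_F$ locally dominates a smooth metric and square integrable meromorphic functions are holomorphic.

On each of the $n+1$ standard affine open sets of $\PP^n$, the metric $h'$ has growth $a$.
By (1) and GAGA, $F'(h')$ is algebraic, and its sections over such an open set form the module $M(h')$.
By Theorem \ref{affine}, these modules are bounded in terms of $n,r,d$.
The intersection of their homogenizations is a bounded graded module defining $F'(h')$.
Hence the regularity of $\pi_*(K_X\otimes E(h))$ is at most some $m_0(n,r,d)$.
For $m\ge m_0$, the sheaf $\pi_*(K_X\otimes E(h)\otimes H^m)$ is therefore globally generated and has no higher cohomology.
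Since $\pi$ is finite, both properties pass to $X$.
\end{proof}

\begin{proof}[\indent\sc Proof of Corollary \ref{hilb}]
Choose $l$ such that $K_X^{-1}\otimes H^l$ has a smooth positive metric, and apply Theorem \ref{main1} to its tensor product with $E$.
We obtain $m_1$, independent of $h$, such that
\[0\le\chi(E(h)\otimes H^m)=h^0(E(h)\otimes H^m)\le h^0(E\otimes H^m)\]
for $m\ge m_1$. The values at $m_1,\dots,m_1+n$ determine the Hilbert polynomial.
\end{proof}

\section{Lower bounds and examples}\label{syz}

We use the examples of Mayr and Meyer in the form given by Bayer and Stillman \cite{BS}.
For each $j\ge1$ there are $l,p=O(j)$ with the following property. For every $e\ge2$ there are nonzero polynomials $f_1,\dots,f_p\in\C[z_1,\dots,z_l]$ of degree at most $e+2$, such that every generating set of their module of syzygies contains an element of degree at least $e^{2^j}$.

\begin{proof}[\indent\sc Proof of Theorem \ref{main2}]
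Put $n=l+2$ and $r=p+1$. Let $(z,u_1,u_2)$ be the coordinates on $\C^n\subset\PP^n$, and let $\epsilon_0,\dots,\epsilon_p$ be the standard frame of $E$ there.
The global sections
\[u_1(\epsilon_i-f_i\epsilon_0),\qquad u_2\epsilon_i\qquad(1\le i\le p)\]
generically generate $E$. The induced metric $h$ is given by
\[|\xi|^2_{h^*}=|u_1|^2\sum_{i=1}^p|\xi_i-f_i\xi_0|^2+|u_2|^2\sum_{i=1}^p|\xi_i|^2.\]

Let $s=(s_0,\dots,s_p)\in M(h)$.
Taking $\xi=(1,0,\dots,0)$ and $\xi=(1,f_1,\dots,f_p)$ in \eqref{pointwise}, we see that $s_0/u_1$ and $(s_0+\sum f_is_i)/u_2$ are locally square integrable, hence holomorphic.
So the restriction of $(s_1,\dots,s_p)$ to $u_1=u_2=0$ is a syzygy of $f_1,\dots,f_p$.

Conversely, let $(s_i(z))$ be a syzygy. Then $s=\sum s_i\epsilon_i=\sum s_i(\epsilon_i-f_i\epsilon_0)$, so
\[|s|_h\le|s|/\max(|u_1|,|u_2|)\in L^2_{loc}.\]
Thus restriction maps $M(h)$ onto the module of syzygies.
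If $E(h)\otimes\OO(m)$ is globally generated, then $M(h)$ is generated in degree at most $m+e+3$, and so is the module of syzygies.
Therefore $m+e+3\ge e^{2^j}$.
\end{proof}

For a positively curved metric, $\log|s|_h$ is a difference of two psh functions.
The following example shows that boundedness does not follow from this property.

\begin{example}\label{quotient}
Let $N\ge1$, $\delta=(N+1)^{-2}$ and $\tau_j=j/(N+1)$ for $0\le j\le N+1$.
On $\C^3$, put $\lambda_j=\tau_j^2\log|z_1|+(1-\tau_j)^2\log|z_2|$, $\psi=\max_j\lambda_j$, and
\[\chi=\Bigl(1-\frac\delta4\Bigr)\log|z_1z_2|+\max\Bigl\{\lambda_0,\ \lambda_{N+1},\ \max_{1\le j\le N}\bigl(\lambda_j+2\log|z_3-j|\bigr)\Bigr\}.\]
Both functions are psh and at most $5\log(1+|z|)+O(1)$.
Let $S$ be the set of points $(0,0,j)$, $1\le j\le N$. We have
\[e^{\psi-\chi}\lesssim|z_1z_2|^{\delta/4-1}\,{\rm dist}(z,S)^{-2}.\]
At $(0,0,j)$, the monomial valuation with weights $(1-\tau_j,\tau_j,\delta/2)$ satisfies $A(v)+v(\lambda_j)-v(\chi)=-\delta/4$.
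By Lemma \ref{box}, $e^{\psi-\chi}$ is not square integrable there.
So the ideal of polynomials $g$ with $|g|e^{\psi-\chi}\in L^2_{loc}$ has zero set exactly $S$.
Since $S$ consists of $N$ collinear points, this ideal needs a generator of degree at least $N$.
\end{example}

\end{document}
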